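\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent\textbf{Proof.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{The stochastic KPP equation in the plane as a scaling limit\\ of locally interacting Brownian particles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Fisher-KPP equation with branching noise is constructed in two space dimensions. Its quadratic term diverges and is defined through a logarithmic renormalization. We prove existence and uniqueness in law, and we show that the solution is the scaling limit of branching Brownian particles with local competition. The limit does not depend on the competition kernel. The proof compares particle systems with different interaction ranges through an approximate self-duality. The duality function carries a correction modeled on the It\^o-Tanaka argument that Hammond and Rezakhanlou, and then Flandoli and Huang, used for deterministic limits.
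\end{abstract}

\section{Introduction}

We study Brownian particles in the plane which proliferate, die, and compete with their close neighbors, in a scaling where the randomness of births and deaths survives in the limit. We show that their empirical measure converges to the solution of the stochastic Fisher-KPP (F-KPP) equation
\begin{equation}\label{spde}
\partial_t u=\tfrac12\Delta u+\beta u-(u^2-\infty\cdot u)+\sqrt{2u}\,\dot W,\qquad x\in\R^2,
\end{equation}
where $\dot W$ is space-time white noise. Giving a meaning to this equation, and proving that it is well posed, is part of the result.

Flandoli and Huang \cite{FH} derived the deterministic F-KPP equation from competing Brownian particles, down to the local regime where each particle sees a bounded number of others. Their work follows the lattice theory \cite{DFL} and the results on moderate interaction \cite{Oel,FLO}. In those limits the demographic noise disappears. The equation that keeps it is the basic continuum model of a population close to extinction. In physics it is known as Reggeon field theory, the field theory of directed percolation \cite{CS,Jan}. In dimension one it needs no renormalization and is well understood. Mueller and Tribe obtained it from the long range contact process and proved that it has a phase transition \cite{MT95,MT94}. It is self-dual \cite{HT}, and the speed of its fronts is studied in \cite{MMQ}.

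The plane is different. Without the quadratic term the solution is super-Brownian motion, a singular measure whose square is undefined. The square root in the noise keeps the equation outside the pathwise theories of singular stochastic PDEs. Rigorous work has gone around this obstacle in three ways. One can keep a lattice or a fixed interaction range \cite{FM,Eth,HW,MP}. One can let two \emph{different} populations interact through their collision local time \cite{EP,Myt99,DEF}. Or one can weaken the competition: Durrett and Perkins \cite{DP} scale the planar contact process so that the coefficient of $u^2$ is of order $1/\log N$, and their limit is super-Brownian motion with a constant drift. For super-Brownian motion itself, a renormalized square exists as a functional of the path \cite{AL,Ros}. We know of no earlier construction of a planar process in which this functional acts back on the dynamics. The present paper provides one.

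We turn to the precise setting. Let $p_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t}$ and $P_t\mu=p_t*\mu$. Let $\cM$ be the space of finite positive measures on $\R^2$, with the weak topology. A \emph{configuration} is a measure $\mu=N^{-1}\sum_j\delta_{x_j}$ made of finitely many particles. Given a kernel $\theta$ and a range $\ep$, put
\[
\theta^\ep(x)=\ep^{-2}\theta(x/\ep),\qquad
\lambda_j=\frac1N\sum_{k\ne j}\theta^\ep(x_j-x_k),\qquad
c_\ep=2\int_0^1(p_{2s}*\theta^\ep)(0)\,ds .
\]
The constant $c_\ep$ measures the competition that a particle suffers from its own close relatives. It equals $\pi^{-1}\log(1/\ep)+O(1)$. We write $\la\mu,\lambda f\ra$ for $N^{-1}\sum_j\lambda_jf(x_j)$.

\begin{definition}
Fix $\beta\in\R$. The particle system with parameters $(\theta,\ep,N)$ is the Markov process on configurations with generator
\begin{align*}
\cL F(\mu)=\sum_j\tfrac12\Delta_{x_j}F(\mu)
&+\sum_j(N+\beta+c_\ep)\big[F(\mu+N^{-1}\delta_{x_j})-F(\mu)\big]\\
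&+\sum_j(N+\lambda_j)\big[F(\mu-N^{-1}\delta_{x_j})-F(\mu)\big].
\end{align*}
\end{definition}

Compared with \cite{FH}, the common rate $N$ has been added to births and deaths, and the birth rate is raised by $c_\ep$. We also leave out the term $k=j$ in $\lambda_j$. Keeping it would amount to lowering $\beta$ by $\theta(0)/(N\ep^2)$.

\begin{condition}\label{cond}
For a constant $A$, fixed throughout:\\
(a). $\theta$ is a H\"older continuous probability density, and $A^{-1}1_{B(0,1/A)}\le\theta\le A1_{B(0,A)}$.\\
(b). $\ep^{-2}\le AN$, and $\ep$ is so small that $\log(1/\ep)\ge1$ and $\beta+c_\ep\ge0$.
\end{condition}

A triple $(\theta,\ep,N)$ satisfying Condition \ref{cond} is called a \emph{model}. The relation between $\ep$ and $N$ is the one assumed in \cite{FH}. It covers the local regime $\ep=N^{-1/2}$ and every moderate regime. For $f\ge0$ bounded with compact support, a \emph{sample of $f$} is the configuration formed by $\lfloor N\int f\rfloor$ independent points with density $f/\int f$.

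To formulate \eqref{spde}, let $\cT=C_b^3\cap L^1$, with norm $\|\phi\|_\cT=\|\phi\|_{C^3_b}+\|\phi\|_{L^1}$. For $\sigma\in(0,1]$, $\phi\in\cT$ and an $\cM$-valued process $X$, set
\begin{align*}
B_\sigma(\mu,\phi)&=\int\phi\,(P_\sigma\mu)^2\,dx-\frac{\log(1/\sigma)}{2\pi}\la\mu,\phi\ra,\\
M^\sigma_t(\phi)&=\la X_t,\phi\ra-\la X_0,\phi\ra-\int_0^t\la X_s,\tfrac12\Delta\phi+\beta\phi\ra\,ds+\int_0^tB_\sigma(X_s,\phi)\,ds .
\end{align*}
The norm of $L^p(\mathbb P)$ is denoted by $\|\cdot\|_p$.

\begin{definition}\label{weak}
A continuous $\cM$-valued process $X$, adapted to a filtration $(\mathcal F_t)$, is a weak solution of \eqref{spde}, with initial datum $u_0$, if $X_0=u_0\,dx$ and the following hold for some $a>0$ and all $T<\infty$, $p<\infty$, $\kappa>0$.\\
(i). $\sup_{t\le T}\|\la X_t,1\ra+\sup_xP_\sigma X_t(x)\|_p\le C\sigma^{-\kappa}$.\\
(ii). For each $\phi\in\cT$ there is a continuous martingale $M(\phi)$, with quadratic variation $2\int_0^t\la X_s,\phi^2\ra ds$, such that
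\[
\sup_{t\le T}\|M_t^\sigma(\phi)-M_t(\phi)\|_p\le C\sigma^a\|\phi\|_\cT .
\]
The constants do not depend on $\sigma$ or $\phi$.
\end{definition}

This notion is in the spirit of the energy solutions of the KPZ equation \cite{GJ,GP}.

\begin{theorem}\label{main}
Let $\beta\in\R$, and let $u_0\ge0$ be bounded, measurable and compactly supported.\\
(a). Equation \eqref{spde} has a weak solution with initial datum $u_0$. It is unique in law, and it is a Markov process.\\
(b). Along any sequence of models with $\ep\to0$, the particle system started from a sample of $u_0$ converges in law to this solution in $D([0,\infty),\cM)$. For nonnegative bounded Lipschitz functions $\phi_i$, the expectation of $\exp(-\sum_{i\le n}\la X_{t_i},\phi_i\ra)$ converges with error $O(\ep^{1/3})$.\\
(c). The solution is self-dual. If $f,g\ge0$ are Lipschitz with compact support, and the subscript denotes the initial datum, then
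\[
\E_f\,e^{-\la X_t,g\ra}=\E_g\,e^{-\la X_t,f\ra}.
\]
\end{theorem}

Part (c) shows that the competition is not lost in the limit. If the solution had the branching property, $-\log\E_fe^{-\la X_t,g\ra}$ would be additive in $f$, hence also in $g$. Comparing $2g$ with $g$, we would find that $\la X_t,g\ra$ is deterministic. Then $M(\phi)$ would be deterministic too, which its quadratic variation forbids unless $f=0$.

In the local regime, and in microscopic units, the particles branch at rate $1+N^{-1}(\frac1{2\pi}\log N+O(1))$ and die at rate $1+N^{-1}\sum_{k\ne j}\theta(x_j-x_k)$. Theorem \ref{main} describes this nearly critical population on times of order $N$ and distances of order $\sqrt N$. We do not treat dimension three, where a second counterterm is expected, nor the long time behavior of \eqref{spde}.

Existence and convergence are proved in Section \ref{sec:proof}, and uniqueness in Section \ref{sec:uniq}.

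\section{Proof of the main result}\label{sec:proof}

The proof has three ingredients. The first is the exponential self-duality known on the line and on the lattice \cite{HT,HW}. Here it holds only approximately; approximate duals were used for uniqueness problems by Mytnik \cite{Myt98,Myt99}. The second is an It\^o-Tanaka correction, as in \cite{HR,FH} and in the Tanaka formula of \cite{AL}. With it, the divergent terms of two different models cancel up to a power of the range. The third is the observation, which goes back to Nelson \cite{Nel}, that in the plane a gain of a power absorbs all the losses in the a priori bounds. We therefore never need such bounds uniformly in $\ep$ at the outset. We compare the ranges $\delta$ and $\delta^2$, sum over scales, and obtain the uniform bounds afterwards.

Fix $T<\infty$ and write $\ell=\log(1/\ep)$. The letter $\kappa$ denotes an arbitrary positive number. Constants may depend on $A,\beta,T,u_0$ and on exponents such as $p,\kappa$, but not on the model. We use repeatedly the Gaussian bounds
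\begin{equation}\label{gauss}
\begin{gathered}
|\nabla p_s|\le Cs^{-1/2}p_{2s},\qquad |\Delta p_s|\le Cs^{-1}p_{2s},\\
|p_{\tau-s}(x+z)-p_\tau(x)|\le C\Big(\frac s\tau+\frac{|z|}{\sqrt\tau}\Big)p_{2\tau}(x)\quad\text{for }0\le s\le\frac\tau2,\ |z|\le A\sqrt\tau .
\end{gathered}
\end{equation}
The size of a configuration is measured by
\[
H=H(\mu)=1+\la\mu,1\ra+\sup_xP_{\ep^2}\mu(x).
\]
Thus $P_s\mu\le H$ for $s\ge\ep^2$. Since $\theta^\ep\le Cp_{\ep^2}$, we have $\lambda_j\le CH$ and $\theta^\ep*P_s\mu\le CH$ for all $s\ge0$, and the same holds for the reflected kernel $\check\theta^\ep$. We call \emph{critical} the births and deaths that occur at rate $N$ per particle. The other jumps have total rate at most $C\ell NH^2$. All jumps together have total rate at most $CN^2H^2$.

We now define the correction. For $2\ep^2\le\tau\le1$ let
\[
q_s(x,x',y)=\int p_s(w-x)\,(\theta^\ep*p_s)(w-x')\,p_{\tau-s}(y-w)\,dw,\qquad q=\int_0^\tau q_s\,ds .
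\]
The function $q$ belongs to $C_b^2$. Indeed, for $s\ge\tau/2$ the first two factors are smooth. For $s\le\tau/2$ the last one is smooth, two derivatives in $x'$ are integrable in $s$ by H\"older continuity of $\theta$, and $\nabla_x=-\nabla_{x'}-\nabla_y$. For a configuration $\mu$ and a finite signed measure $\nu$ put
\[
\rho(y)=\frac1{N^2}\sum_{j\ne k}q(x_j,x_k,y),\qquad R(\mu,\nu)=\la\nu,\rho\ra .
\]
We also need the even kernel
\[
k_\tau=\frac{\log\tau}{2\pi}\,p_\tau+\int_0^\tau\frac{p_{\tau-s/2}-p_\tau}{2\pi s}\,ds ,
\]
which does not depend on the model.

\begin{proposition}\label{tanaka}
Let $K=\sup_xP_{\tau/2}|\nu|(x)$.\\
(i). $0\le\rho\le C\tau HP_\tau\mu$ and $|\nabla\rho|\le C\sqrt\tau H^2$. In particular $|R|\le C\tau H^2K$.\\
(ii). A birth or a death in $\mu$ changes $R$ by at most $C\tau HK/N$, and $|\nabla_{x_j}R|\le C\sqrt\tau HK/N$.\\
(iii). With $\cL$ acting on $\mu$,
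\begin{align*}
\cL R-\tfrac12\la\nu,\Delta\rho\ra={}&\la\nu,(P_\tau\mu)^2\ra-\la\mu,(\lambda-c_\ep)P_\tau\nu\ra+\la\mu,k_\tau*\nu\ra\\
&+O\big(\ell(\tau+\ep\tau^{-1/2})H^3K\big).
\end{align*}
\end{proposition}

\begin{proof}
By linearity we may assume $\nu\ge0$. Restoring the terms $j=k$ gives
\[
\rho\le\int_0^\tau P_{\tau-s}\big[P_s\mu\cdot\theta^\ep*P_s\mu\big]\,ds\le C\tau HP_\tau\mu .
\]
For the gradient, $p_{\tau-s}$ is replaced by $C(\tau-s)^{-1/2}p_{2(\tau-s)}$. This proves (i).

Duplicating particle $j$ increases $R$ by $g(x_j)/N$, where
\[
g=\int_0^\tau\Big\{p_s*\big[(\theta^\ep*P_s\mu)\,P_{\tau-s}\nu\big]+\check\theta^\ep*p_s*\big[P_s\mu\,P_{\tau-s}\nu\big]\Big\}\,ds .
\]
Removing it decreases $R$ by the nonnegative amount $g(x_j)/N-2N^{-2}\int q(x_j,x_j,y)\nu(dy)$. The first term in braces is at most $CHP_\tau\nu\le CHK$. The second is also at most $CHK$: use $P_{\tau-s}\nu\le K$ if $s\le\tau/2$, and $P_s\mu\le H$ if $s\ge\tau/2$. For $\nabla_{x_j}R$, the outer $p_s$ is replaced by $Cs^{-1/2}p_{2s}$ and the same bounds apply. This proves (ii).

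For (iii), the non-critical jumps contribute $O(\ell\tau H^3K)$, by (ii). Next,
\[
\tfrac12(\Delta_x+\Delta_{x'}-\Delta_y)q=\int_0^\tau\partial_sq_s\,ds
=p_\tau(y-x)\big[(\theta^\ep*p_\tau)(y-x')-\theta^\ep(x-x')\big].
\]
Sum over $j\ne k$ and integrate against $\nu$. The second term gives exactly $-\la\mu,\lambda P_\tau\nu\ra$. The first gives $\la\nu,(P_\tau\mu)^2\ra$ up to two errors. Restoring the terms $j=k$ costs $CHK/(N\tau)$, and replacing $\theta^\ep*P_\tau\mu$ by $P_\tau\mu$ costs $C\ep\tau^{-1/2}H^2K$. Both are acceptable, because $1/N\le A\ep^2$.

The critical jumps contribute $\iint2q(x,x,y)\mu(dx)\nu(dy)$. From the identity $p_s(w)p_s(w-z)=p_{2s}(z)p_{s/2}(w-z/2)$ we get
\[
2q(x,x,y)=2\int\theta^\ep(z)\int_0^\tau p_{2s}(z)\,p_{\tau-s/2}(x-y+z/2)\,ds\,dz .
\]
Dropping $z/2$ costs $C\ell\ep\tau^{-1/2}p_{2\tau}(x-y)$, by \eqref{gauss}. Now write $p_{\tau-s/2}=p_\tau+(p_{\tau-s/2}-p_\tau)$, and note that on the support of $\theta^\ep$
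\[
0\le\frac1{4\pi s}-p_{2s}(z)\le\frac Cs\min\Big(1,\frac{\ep^2}s\Big).
\]
The coefficient of $p_\tau$ is therefore
\[
c_\ep-2\int_\tau^1(p_{2s}*\theta^\ep)(0)\,ds=c_\ep+\frac{\log\tau}{2\pi}+O(\ep^2/\tau).
\]
In the other part, replacing $p_{2s}(z)$ by $1/(4\pi s)$ costs $C\ell\ep^2\tau^{-1}p_{2\tau}(x-y)$. Hence
\[
2q(x,x,y)=(c_\ep p_\tau+k_\tau)(x-y)+O(\ell\ep\tau^{-1/2})\,p_{2\tau}(x-y),
\]
and (iii) follows.
\end{proof}

The errors above are polynomial in $H$, so we need to control its moments. A random configuration $\mu$, given for each model, is called \emph{tame} if for all $p$ and $\kappa$
\[
\|H(\mu)\|_p\le C\ep^{-\kappa},\qquad \E\la\mu,e^{|\cdot|}\ra\le e^{C\ell^2}.
\]
The sum of two tame configurations is tame.

\begin{lemma}\label{tame}
(a). If $0\le f\le C$ and $f$ is supported in $B(0,C\ell^2)$, a sample $\mu$ of $f$ is tame. Moreover, for bounded $g$,
\begin{equation}\label{sample}
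\E\Big|\la\mu,g\ra-\int fg\,dx\Big|\le C\ell^2\ep\,\|g\|_\infty .
\end{equation}
(b). If $X_0$ is tame, then $X_t$ is tame, uniformly in $t\le T$.
\end{lemma}

\begin{proof}
We start with a remark. Suppose that $\mu$ is supported in $B(0,r)$, with $r\le C\ell^2$. Then the supremum of $P_{\ep^2}\mu$ is attained in the closure of that ball. Since $p_{\ep^2}(x-\cdot)\le Cp_{2\ep^2}(x'-\cdot)$ for $|x-x'|\le\ep$, it is at most $C$ times the maximum of $P_{2\ep^2}\mu$ over $C\ell^4\ep^{-2}$ grid points. Taking the maximum multiplies $L^p$ norms by at most $(C\ell^4\ep^{-2})^{1/p}$, and $p$ is arbitrarily large. So it is enough to prove $\|P_{2\ep^2}\mu(x)\|_p\le C\ep^{-\kappa}$ for each $x$.

(a). The mass of $\mu$ is at most $C\ell^4$. For $g=p_{2\ep^2}(x-\cdot)$ we have $g/N\le A$, so
\[
\E e^{\la\mu,g\ra}\le\exp\Big(N\int f(e^{g/N}-1)\,dx\Big)\le C .
\]
This gives tameness, and \eqref{sample} is a variance bound.

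(b). Let $0\le f\le CN$ be smooth, $Z=1+\la\mu,f\ra$ and $p\ge2$. We use Taylor's formula, and for the deaths due to competition the inequality $(Z-v)^p-Z^p\le-vZ^{p-1}$, valid for $0\le v\le Z$. This gives
\begin{align}
\cL Z^p\le{}&pZ^{p-1}\la\mu,\tfrac12\Delta f+(\beta+c_\ep)f\ra-Z^{p-1}\la\mu,\lambda f\ra\notag\\
&+CZ^{p-2}\la\mu,f^2+N^{-1}|\nabla f|^2\ra .\label{power}
\end{align}

\textbf{Step 1}. With $f=1$, \eqref{power} gives $\E\la X_t,1\ra^p\le C\ep^{-C}$. Ignoring competition, $\E\la X_t,e^{|\cdot|}\ra\le Ce^{C\ell}\E\la X_0,e^{|\cdot|}\ra$, which is the second requirement of tameness. Hence, for $r=C\ell^2$ with $C$ large,
\begin{equation}\label{far}
\E X_t(|x|>r)\le e^{-\ell^2}.
\end{equation}
By Cauchy-Schwarz, all moments of $\ep^{-2}X_t(|x|>r)$ are bounded. The particles outside $B(0,r)$ thus contribute $O(1)$ to $\|H(X_t)\|_p$.

\textbf{Step 2}. Take $f=\exp(-\sqrt{1+|\cdot-x|^2})$ and $W=\la\mu,f\ra$. Divide the plane into squares $Q$ of side $\ep/(2A)$. Let $n_Q$ be the number of particles in $Q$, and $f_Q$ the value of $f$ at its center. We have $\sum_Qf_Q\le C\ep^{-2}$. By Condition \ref{cond} and Cauchy-Schwarz,
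\[
\la\mu,\lambda f\ra\ge\frac c{N^2\ep^2}\sum_Qf_Qn_Q(n_Q-1)\ge c'W^2-CW .
\]
So \eqref{power} yields $\cL Z^p\le C\ell Z^p-cZ^{p+1}$. By Jensen's inequality, $\|Z_t\|_p\le\max(\|Z_0\|_p,C\ell)\le C\ep^{-\kappa}$, uniformly in $x$. Covering $B(0,r)$ by $C\ell^4$ unit balls, we get $\|\la X_t,1\ra\|_p\le C\ep^{-\kappa}$.

\textbf{Step 3}. Take the time-dependent function $f=p_v(x-\cdot)$, with $v=t-s+2\ep^2$. It solves $\partial_sf+\frac12\Delta f=0$, and $f^2+N^{-1}|\nabla f|^2\le Cf/v$ because $Nv\ge2/A$. So \eqref{power} gives
\[
\frac d{ds}\|Z_s\|_p\le C\ell\|Z_s\|_p+\frac Cv .
\]
Integrate from $s_0=\max(t-1/\ell,0)$ to $t$. We obtain $\|P_{2\ep^2}X_t(x)\|_p\le C(\|Z_{s_0}\|_p+\ell)$. If $s_0=0$, then $Z_{s_0}\le H(X_0)$. Otherwise $Z_{s_0}\le C\ell(1+W_{s_0})$, which is controlled by Step 2. The initial remark, applied to the particles in $B(0,r)$, ends the proof.
\end{proof}

\noindent\textbf{Step I: comparison of two models.} Primes refer to a second model, with the same $\beta$.

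\begin{proposition}\label{dual}
Let $X$ and $Y$ be independent particle systems with tame initial configurations, and with ranges $\ep,\ep'\in[\delta^2,\delta]$, where $\delta\le1/2$. Let $F$, with $|F|\le1$, be determined by the past of $X$ at its starting time. Then for $t\le T$
\[
\big|\E\big[Fe^{-\la X_t,P_\delta Y_0\ra}\big]-\E\big[Fe^{-\la X_0,P_\delta Y_t\ra}\big]\big|\le C\delta^{1/3}.
\]
\end{proposition}

\begin{proof}
Take $\tau=\delta$. For configurations $\mu,\nu$ of the two models put
\[
\phi=P_\tau\nu,\qquad\psi=P_\tau\mu,\qquad\Pi=\la\mu,\phi\ra=\la\nu,\psi\ra,\qquad G=H(\mu)H'(\nu).
\]
Let $R=R(\mu,\nu)=\la\nu,\rho\ra$, and let $R'=R'(\nu,\mu)=\la\mu,\rho'\ra$ be the correction for the second model. Our duality function is
\[
D(\mu,\nu)=e^{-\Pi}(1+R+R').
\]
The generators $\cL$ and $\cL'$ act on $\mu$ and $\nu$ respectively. We write $\approx$ for equality up to $O(\log(1/\delta)\sqrt\delta\,G^5)$, and claim that
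\begin{equation}\label{claim}
(\cL-\cL')D\approx0 .
\end{equation}

We have $\phi\le G$, $|\nabla\phi|\le C\tau^{-1/2}G$ and $1/N\le A\delta^2$. Expand to second order for the critical jumps and to first order for the others. Since $\Pi\ge0$ both before and after a jump, the Taylor remainders contain no exponential factor, and
\[
\cL e^{-\Pi}=e^{-\Pi}\la\mu,-\tfrac12\Delta\phi-\beta\phi+(\lambda-c_\ep)\phi+\phi^2\ra+O(\ell\delta G^3).
\]
Subtract the analogous formula for $\cL'$. The Laplacians and the terms in $\beta$ cancel, so
\begin{equation}\label{exp}
(\cL-\cL')e^{-\Pi}=e^{-\Pi}\big[\la\mu,(\lambda-c_\ep)\phi+\phi^2\ra-\la\nu,(\lambda'-c'_{\ep'})\psi+\psi^2\ra\big]+O(\ell\delta G^3).
\end{equation}
As $R$ is linear in $\nu$, Proposition \ref{tanaka}(i) gives
\[
\cL'R=\la\nu,\tfrac12\Delta\rho+(\beta+c'_{\ep'}-\lambda')\rho\ra\approx\tfrac12\la\nu,\Delta\rho\ra .
\]
By Proposition \ref{tanaka}(iii), and by symmetry,
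\begin{align}
(\cL-\cL')R&\approx\la\nu,\psi^2\ra-\la\mu,(\lambda-c_\ep)\phi\ra+\la\mu,k_\tau*\nu\ra,\label{R1}\\
(\cL-\cL')R'&\approx-\la\mu,\phi^2\ra+\la\nu,(\lambda'-c'_{\ep'})\psi\ra-\la\nu,k_\tau*\mu\ra .\label{R2}
\end{align}
The kernel $k_\tau$ is even and is the same for both models. Hence the right sides of \eqref{R1} and \eqref{R2} add up to exactly the opposite of the bracket in \eqref{exp}.

Two kinds of terms remain in the product rule for $(\cL-\cL')D$. The first is $(R+R')(\cL-\cL')e^{-\Pi}$. It is $\approx0$, because $R+R'\le C\tau G^2$ and \eqref{exp} is $O(\ell G^3)$. The second is the carr\'e du champ between $e^{-\Pi}$ and $R+R'$. A jump of $\mu$ changes these two functions by at most $H'/N$ and $C\tau G^2/N$. Their gradients in one particle of $\mu$ are at most $C\tau^{-1/2}H'/N$ and $C\sqrt\tau G^2/N$. There are at most $NH$ particles, and the total jump rate is at most $CN^2H^2$. The carr\'e du champ of $\cL$ is thus $O((\tau+1/N)G^4)\approx0$, and the same holds for $\cL'$. This proves \eqref{claim}.

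For fixed models, $D$, $\cL D$ and $\cL'D$ are continuous and grow polynomially in the numbers of particles. Therefore $s\mapsto\E[FD(X_s,Y_{t-s})]$ is differentiable, with derivative $\E[F(\cL-\cL')D(X_s,Y_{t-s})]$. By \eqref{claim} and Lemma \ref{tame}, the derivative is $O(\delta^{1/3})$. Finally, $|D-e^{-\Pi}|\le C\delta G^2$.
\end{proof}

From now on, $X$ and $\tilde X$ denote particle systems started from samples of $u_0$. We write $\|\phi\|_{\rm Lip}$ for the supremum norm plus the Lipschitz constant.

\begin{corollary}\label{laplace}
Let $t_1,\dots,t_n\le T$, let $\phi_i\ge0$ satisfy $\|\phi_i\|_{\rm Lip}\le1$, and put $L(X)=\E\exp(-\sum_i\la X_{t_i},\phi_i\ra)$. If $X$ and $\tilde X$ have ranges at most $\delta$, then
\[
|L(X)-L(\tilde X)|\le C_n\delta^{1/3}.
\]
\end{corollary}

\begin{proof}
We may assume that $\delta$ is small and $0=t_0\le t_1\le\dots\le t_n$. Suppose first that both ranges lie in $[\delta^2,\delta]$. Multiply $\phi_i$ by a $1$-Lipschitz cutoff equal to one on $B(0,C\log^2(1/\delta))$, with $C$ so large that \eqref{far} applies to all such models. Call the result $f_i$.

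Fix a reference model of range $\delta$, and let $\nu_i$ be independent samples of $f_i$ for it. Put $Z_n=0$. Define $Z_{i-1}$ by running the reference model from $Z_i+\nu_i$ for a time $t_i-t_{i-1}$, independently of $X$. All these configurations are tame. Set
\[
F_i=\exp\Big(-\sum_{j\le i}\la X_{t_j},\phi_j\ra\Big),\qquad a_i=\E\big[F_i\,e^{-\la X_{t_i},P_\delta Z_i\ra}\big],
\]
so that $a_n=L(X)$. By \eqref{sample}, \eqref{far} and $\|P_\delta f_i-f_i\|_\infty\le C\sqrt\delta$,
\[
\E\big|\la X_{t_i},\phi_i\ra-\la X_{t_i},P_\delta\nu_i\ra\big|\le C\delta^{1/3}.
\]
Together with Proposition \ref{dual} on $[t_{i-1},t_i]$, this gives $|a_i-a_{i-1}|\le C\delta^{1/3}$. Applying \eqref{sample} to $X_0$, we arrive at
\begin{equation}\label{rep}
L(X)=\E\,e^{-\la Z_0,P_\delta u_0\ra}+O(\delta^{1/3}).
\end{equation}
The first term on the right is the same for $X$ and $\tilde X$. This proves the claim in the special case.

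In general, pass through models of ranges $\delta,\delta^2,\delta^4,\dots$ and sum the errors.
\end{proof}

\noindent\textbf{Step II: uniform bounds and tightness.} A \emph{monomial} of degree at most $n$ is a functional
\[
\prod_i\la X_{t_i},\phi_i\ra\,\prod_je^{-\la X_{s_j},\psi_j\ra}
\]
with at most $n$ factors of each kind. Here the times are at most $T$, the functions $\psi_j$ are nonnegative, and $\|\phi_i\|_{\rm Lip},\|\psi_j\|_{\rm Lip}\le1$. A \emph{polynomial of size $S$} is an integral of such monomials against a complex measure of total variation at most $S$.

\begin{lemma}\label{transfer}
(a). For every $p$, $\|\la X_t,1\ra\|_p$ is bounded uniformly in $t\le T$ and in the model.\\
(b). Let $F$ be a polynomial of size $S$ and degree at most $n$. If $X$ and $\tilde X$ have ranges at most $\delta$, then
\[
|\E F(X)-\E F(\tilde X)|\le C_nS\,\delta^{1/(3n+3)}.
\]
\end{lemma}

\begin{proof}
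(a). For small $h>0$ we have $\mathbb P(\la X_t,1\ra>1/h)\le C\,\E(1-e^{-h\la X_t,1\ra})^n$. Put $\delta=h^{3n}$. If $\ep\ge\delta$, the right side is at most $Ch^n\delta^{-\kappa}$, by Lemma \ref{tame}. If $\ep<\delta$, expand the power and use Corollary \ref{laplace} to pass to a model of range $\delta$. This costs $C\delta^{1/3}=Ch^n$. In both cases the probability is at most $Ch^{n-1}$, and $n$ is arbitrary.

(b). It suffices to treat a monomial with $\phi_i\ge0$. Replace each factor $z=\la X_{t_i},\phi_i\ra$ by $(1-e^{-hz})/h$, which differs from it by at most $hz^2$. By (a), the expectation changes by $O(h)$. To the new expression Corollary \ref{laplace} applies, with error $Ch^{-n}\delta^{1/3}$. Choose $h=\delta^{1/(3n+3)}$.
\end{proof}

For a particle system and $\phi\in C_b^2$, the process
\begin{equation}\label{mart}
m_t(\phi)=\la X_t,\phi\ra-\la X_0,\phi\ra-\int_0^t\la X_s,\tfrac12\Delta\phi+\beta\phi-(\lambda-c_\ep)\phi\ra\,ds
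\end{equation}
is a martingale with jumps $O(1/N)$. Its predictable quadratic variation has density $2\la X_s,\phi^2\ra+O(\ell H(X_s)^2/N)$.

\begin{lemma}\label{tight}
Along any sequence of models with $\ep\to0$, the laws of $X$ are tight in $D([0,\infty),\cM)$, and all limit points are continuous.
\end{lemma}

\begin{proof}
We use Jakubowski's criterion in the form of \cite[Theorem II.4.1]{Per}. It requires that $\la X,\phi\ra$ be tight with continuous limit points for all $\phi\in C_b^2$. It also requires that $\sup_{t\le T}X_t(|x|>r)\to0$ in probability as $r\to\infty$, uniformly along the sequence.

Let $\|\phi\|_{C_b^2}\le1$ and $\ep^2\le h\le1$. By \eqref{mart}, Burkholder's inequality and Lemma \ref{tame},
\begin{equation}\label{inc}
\E\sup_{s\le t\le s+h}|\la X_t-X_s,\phi\ra|^4\le C\ep^{-\kappa}(h^2+hN^{-2})\le C\ep^{-\kappa}h^2 .
\end{equation}
We deduce the uniform bound
\begin{equation}\label{kolm}
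\E|\la X_{s+h}-X_s,\phi\ra|^4\le Ch^{3/2}.
\end{equation}
If $\ep\ge h^{30}$, it follows from \eqref{inc}. Otherwise Lemma \ref{transfer}(b), with $n=4$, reduces it to a model of range $h^{30}$ at the cost $Ch^2$.

By \eqref{kolm} and Kolmogorov's criterion, the linear interpolation of $\la X,\phi\ra$ on the time grid $\ep^2\mathbb N$ has a tight H\"older norm, uniformly in $\phi$. By \eqref{inc}, its uniform distance from $\la X,\phi\ra$ has fourth moment at most $C\ep^{2-\kappa}$. This gives the first requirement.

For the second, let $\phi_r$ be a smooth function with $1_{|x|>2r}\le\phi_r\le1_{|x|>r}$ and bounded $C_b^2$ norm. Comparing with a tame model of range $\delta$, we get
\[
\limsup_{\ep\to0}\E\la X_t,\phi_r\ra\le C\delta^{1/6}+e^{C\log^2(1/\delta)-r}.
\]
So the left side tends to zero as $r\to\infty$. The modulus of continuity obtained above is uniform in $r$, and the supremum over $t\le T$ tends to zero in probability as well.
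\end{proof}

By Corollary \ref{laplace}, all limit points have the same finite-dimensional distributions, whatever the sequence of models. Hence the particle systems converge in law to a continuous process $X^*$, at the rate stated in Theorem \ref{main}(b). Letting $\delta\to0$ in \eqref{rep}, with $n=1$, gives the self-duality in Theorem \ref{main}(c) for $X^*$.

By the uniform moment bounds, Lemma \ref{transfer} remains true with $X^*$ in place of $\tilde X$. We use it in the following form, which we call \emph{transfer}. Consider a polynomial of fixed degree and size at most $C\sigma^{-C}$. Its expectations under $X^*$ and under a model of range $\ep=\sigma^m$ differ by at most a prescribed power of $\sigma$, if $m$ is large enough. For fixed $m$, the factor $\ep^{-\kappa}$ is still an arbitrarily small power of $1/\sigma$.

\medskip
\noindent\textbf{Step III: the limit equation.}

\begin{proposition}\label{exist}
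$X^*$ is a weak solution of \eqref{spde} in its own filtration, with $a=1/2$.
\end{proposition}

\begin{proof}
\textbf{Step 1}. For an integer $p\ge2$, Fourier inversion gives
\[
\int(P_\sigma\mu)^p\,dx=C\int_{\xi_1+\dots+\xi_p=0}\prod_{j=1}^pe^{-\sigma|\xi_j|^2/2}\la\mu,e^{i\xi_j\cdot x}\ra\,d\xi .
\]
This is a polynomial of size $C\sigma^{-C}$. For a particle system with $\ep^2\le\sigma$ it is at most $H^p$. By Lemma \ref{tame} and transfer, $\E\int(P_\sigma X^*_t)^p\,dx\le C\sigma^{-\kappa}$. Since $\sup P_{2\sigma}\mu\le C\sigma^{-1/p}\|P_\sigma\mu\|_{L^p(dx)}$ and $p$ is arbitrary, Definition \ref{weak}(i) follows.

\textbf{Step 2}. Let $\|\phi\|_\cT\le1$, and consider a model with $\ep\le\sigma^2$. Apply Proposition \ref{tanaka} with $\tau=\sigma$ and $\nu=\phi\,dx$. We have
\[
P_\sigma\phi=\phi+O(\sigma),\qquad k_\sigma*\phi=\frac{\log\sigma}{2\pi}\phi+O(\ell\sigma),\qquad
\Big|\int\rho\,\Delta\phi\,dx\Big|\le C\sigma H^2 .
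\]
Therefore
\[
\cL R=B_\sigma(\mu,\phi)-\la\mu,(\lambda-c_\ep)\phi\ra+O(\ell\sigma H^3).
\]
Along the particle system, the time integral of the first two terms on the right is $M^\sigma_t(\phi)-m_t(\phi)$. Moreover $|R|\le C\sigma H^2$. By Proposition \ref{tanaka}(ii) and Burkholder's inequality, the martingale part of $R(X_t,\nu)$ has $L^p$ norm at most $C\sigma\ep^{-\kappa}$. Hence
\begin{equation}\label{close}
\sup_{t\le T}\|M^\sigma_t(\phi)-m_t(\phi)\|_p\le C\sigma\ep^{-\kappa}.
\end{equation}

\textbf{Step 3}. The functional $M_t^\sigma(\phi)$ is a polynomial of size $C\sigma^{-3}$. Let $\sigma^2\le\sigma'\le\sigma$, and let $p$ be even. Apply \eqref{close} to $\sigma$ and $\sigma'$ with $\ep=\sigma^m$, and transfer the $p$-th power of the difference. For $X^*$ we obtain
\[
\|M^\sigma_t(\phi)-M^{\sigma'}_t(\phi)\|_p\le C\sigma^{1/2}.
\]
Summing over the scales $\sigma,\sigma^2,\sigma^4,\dots$, we see that $M_t^\sigma(\phi)$ converges in $L^p$ to a limit $M_t(\phi)$, at rate $\sigma^{1/2}$.

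Let $s<t$, and let $F$ be a product of exponentials as in a monomial, at times up to $s$. For the particle system, with $\Delta m=m_t(\phi)-m_s(\phi)$,
\begin{gather*}
\E[F\,\Delta m]=0,\qquad \E\Big[F\Big((\Delta m)^2-2\int_s^t\la X_r,\phi^2\ra dr\Big)\Big]=o(1),\\
\E(\Delta m)^4\le C(t-s)^2+o(1),
\end{gather*}
as $\ep\to0$. The last bound uses Lemma \ref{transfer}(a). Take $\ep=\sigma^m$, replace $m(\phi)$ by $M^\sigma(\phi)$ using \eqref{close}, transfer to $X^*$, and let $\sigma\to0$. The three relations then hold for $M(\phi)$, without the terms $o(1)$. The third gives a continuous version. The first two say that it is a martingale with the required quadratic variation.
\end{proof}

To complete the proof of Theorem \ref{main}, it remains to prove uniqueness and the Markov property.

\section{Uniqueness of weak solutions of the stochastic F-KPP equation}\label{sec:uniq}

We repeat the duality argument with a weak solution in place of one of the two particle systems. The drift of a weak solution is known only through its approximations $B_\sigma$, so It\^o's formula has to be used in an approximate form.

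Let $f\ge0$ be Lipschitz with compact support, and let $t>0$. For each small $\delta$, fix a model of range $\delta$, and let $Y$ be its particle system started from a sample of $f$. Define
\[
\Phi_\delta(\mu)=\int_0^t\E\,e^{-\la\mu,P_\delta Y_s\ra}\,ds,\qquad\mu\in\cM .
\]

\begin{proposition}\label{cond-law}
For every weak solution $X$ and every $s_0\ge0$,
\[
\E\Big[\int_0^te^{-\la X_{s_0+s},f\ra}\,ds\,\Big|\,\mathcal F_{s_0}\Big]=\lim_{\delta\to0}\Phi_\delta(X_{s_0})\qquad\text{in }L^1 .
\]
\end{proposition}

\begin{proof}
Take $Y$ independent of $X$ and of its filtration, and let primes refer to $Y$. Let $F$ be $\mathcal F_{s_0}$-measurable with $|F|\le1$. We use three scales,
\[
\tau=\delta,\qquad\sigma=\delta^m,\qquad\eta=\sigma^m,
\]
where $m\ge2$ is large and depends on the exponent $a$ of Definition \ref{weak}. Constants that appear as exponents below do not depend on $m$.

For $\mu\in\cM$ and a configuration $\nu$ of $Y$, define $\phi,\psi,\Pi$ and $R'=\la\mu,\rho'\ra$ as in the proof of Proposition \ref{dual}. Put
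\begin{gather*}
\bar\rho=\int_\sigma^\tau P_{\tau-s}\big[(P_s\mu)^2\big]\,ds,\qquad\bar R=\la\nu,\bar\rho\ra,\qquad\bar D=e^{-\Pi}(1+\bar R+R'),\\
\bar H=1+\la\mu,1\ra+\sup_xP_\eta\mu(x),\qquad G=\bar H\,H'(\nu).
\end{gather*}
By Definition \ref{weak}(i), $\|\bar H(X_s)\|_p\le C\delta^{-\kappa}$ for all $p$ and $\kappa$. The function $\bar\rho$ satisfies the bounds of Proposition \ref{tanaka}(i), with $\bar H$ in place of $H$, for the same reason as $\rho$. The derivative of $\bar R+R'$ with respect to $\mu$ is
\[
g=\bar g+\rho',\qquad\bar g=2\int_\sigma^\tau P_s\big[P_s\mu\,P_{\tau-s}\nu\big]\,ds,
\]
and $0\le g\le C\tau G^2$.

\textbf{Step 1}. Define
\begin{align*}
\mathcal A\bar D={}&\bar D\,\big[\la\mu,\phi^2-\tfrac12\Delta\phi-\beta\phi\ra+B_\sigma(\mu,\phi)\big]\\
&+e^{-\Pi}\Big[\la\mu,\tfrac12\Delta g+\beta g-2\phi g\ra-B_\eta(\mu,g)+\int_\sigma^\tau\frac{\la\mu,P_{\tau-s/2}\nu\ra}{2\pi s}\,ds\Big].
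\end{align*}
We claim that for fixed $\nu$ and $s_0\le s_1\le s_0+t$,
\begin{equation}\label{ito}
\E\Big[F\Big(\bar D(X_{s_1},\nu)-\bar D(X_{s_0},\nu)-\int_{s_0}^{s_1}\mathcal A\bar D(X_r,\nu)\,dr\Big)\Big]=O\big(\delta H'(\nu)^C\big).
\end{equation}

For $w\in\cT$ and $\zeta\in\{\sigma,\eta\}$, the process
\[
S^\zeta_r(w)=\la X_r,w\ra-M_r^\zeta(w)+M_r(w)
\]
is a continuous semimartingale. Its drift is $\la X_r,\frac12\Delta w+\beta w\ra-B_\zeta(X_r,w)$, and its martingale part is $M(w)$. It differs from $\la X_r,w\ra$ by at most $C\zeta^a\|w\|_\cT$ in every $L^p$. By polarization, $M(w)$ and $M(w')$ have covariation $2\int\la X_r,ww'\ra dr$.

The function $\bar D$ is a superposition of the products
\[
e^{-\la\mu,\phi\ra},\qquad e^{-\la\mu,\phi\ra}\la\mu,\rho'\ra,\qquad e^{-\la\mu,\phi\ra}\la\mu,p_s(x-\cdot)\ra^2 .
\]
The last one is integrated over $s\in[\sigma,\tau]$ and $x\in\R^2$ against $P_{\tau-s}\nu(x)\,dx\,ds$. We have $\|p_s\|_\cT\le C\sigma^{-C}$ and $\|\phi\|_\cT+\|\rho'\|_\cT\le C\delta^{-C}H'(\nu)^2$. For $\rho'$, differentiate the last factor of $q_s$ when $s\le\tau/2$, and the first two otherwise.

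Extend $z\mapsto e^{-z}$ from $[0,\infty)$ to a function in $C_b^3(\R)$. In each product, replace the exponent by $S^\sigma(\phi)$, and the other factors by $S^\eta(\rho')$ or $S^\eta(p_s(x-\cdot))$. Apply It\^o's formula, multiply by $F$ and take expectations. Then undo the replacements in two stages.

Undoing those at scale $\eta$ costs $C\eta^a\sigma^{-C}\delta^{-\kappa}H'(\nu)^C$. After this, by \eqref{gauss}, every term that multiplies the exponential or one of its derivatives is bounded by $C\delta^{-C}G^C$. The exception is the third product, where the bound has an extra factor $1/s$; its integral over $[\sigma,\tau]$ is only logarithmic. Undoing the replacement in the exponent therefore costs $C\sigma^a\delta^{-C}H'(\nu)^C$. For large $m$, both errors are $O(\delta H'(\nu)^C)$.

Now integrate in $s$ and $x$, using $2p_s^2=(2\pi s)^{-1}p_{s/2}$ for the quadratic variation of $M(p_s(x-\cdot))$. The resulting drift is $\mathcal A\bar D$, which proves \eqref{ito}.

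\textbf{Step 2}. We show that
\begin{equation}\label{cancel}
\mathcal A\bar D-\cL'\bar D\approx0,
\end{equation}
where $\approx$ has the same meaning as in \eqref{claim}. The bound on $g$ shows that $\la\mu,\beta g-2\phi g\ra\approx0$ and $B_\eta(\mu,g)\approx0$. Differentiating $\int(P_s\mu)^2P_{\tau-s}\nu\,dx$ in $s$ gives
\[
\tfrac12\la\mu,\Delta\bar g\ra-\tfrac12\la\nu,\Delta\bar\rho\ra=\la\nu,\psi^2\ra-\int(P_\sigma\mu)^2P_{\tau-\sigma}\nu\,dx .
\]
By \eqref{gauss}, $P_{\tau-\sigma}\nu=\phi+O(H'\sigma/\tau)$, and
\[
\int_\sigma^\tau\frac{p_{\tau-s/2}}{2\pi s}\,ds=k_\tau+\frac{\log(1/\sigma)}{2\pi}\,p_\tau+O(\sigma/\tau)\,p_{2\tau}.
\]
Since $\sigma/\tau\le\delta$ and $\cL'\bar R\approx\frac12\la\nu,\Delta\bar\rho\ra$, we obtain
\[
\tfrac12\la\mu,\Delta\bar g\ra+\int_\sigma^\tau\frac{\la\mu,P_{\tau-s/2}\nu\ra}{2\pi s}\,ds-\cL'\bar R
\approx\la\nu,\psi^2\ra-B_\sigma(\mu,\phi)+\la\mu,k_\tau*\nu\ra .
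\]
This is \eqref{R1}, with $B_\sigma(\mu,\phi)$ in place of $\la\mu,(\lambda-c_\ep)\phi\ra$. The first line of $\mathcal A\bar D$ gives \eqref{exp} with the same substitution. Proposition \ref{tanaka}(iii) for the model of $Y$ shows that $\frac12\la\mu,\Delta\rho'\ra-\cL'R'$ is given by the right side of \eqref{R2}; here $\mu$ is allowed to be any finite measure. The three expressions cancel as before.

The other terms in the product rule for $\cL'$ are estimated as in the proof of \eqref{claim}. That estimate used only Proposition \ref{tanaka}(i) for $\rho$ and Proposition \ref{tanaka}(i), (ii) for $R'$. This proves \eqref{cancel}.

\textbf{Step 3}. We conclude by integrating over a triangle, as in \cite[Section 4.4]{EK}. Let $h(s,r)$, $h_1(s,r)$ and $h_2(s,r)$ be the expectations of $F$ times $\bar D$, $\mathcal A\bar D$ and $\cL'\bar D$, evaluated at $(X_{s_0+s},Y_r)$. By \eqref{ito} and Lemma \ref{tame}, and by Dynkin's formula for $Y$,
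\begin{align*}
h(s,r)-h(0,r)&=\int_0^sh_1(s',r)\,ds'+O(\delta^{1/3}),\\
h(s,r)-h(s,0)&=\int_0^rh_2(s,r')\,dr' .
\end{align*}
Integrate both identities along $s+r=t$ and subtract. By \eqref{cancel},
\[
\int_0^t\big[h(s,0)-h(0,s)\big]\,ds=\iint_{s+r\le t}(h_1-h_2)\,ds\,dr+O(\delta^{1/3})=O(\delta^{1/3}).
\]
We have $|\bar D-e^{-\Pi}|\le C\delta G^2$. By \eqref{sample}, $\E|\la X_s,P_\delta Y_0\ra-\la X_s,f\ra|\le C\delta^{1/3}$. Hence
\[
\Big|\E\Big[F\int_0^te^{-\la X_{s_0+s},f\ra}\,ds\Big]-\E\big[F\,\Phi_\delta(X_{s_0})\big]\Big|\le C\delta^{1/3},
\]
uniformly in $F$. This is the assertion.
\end{proof}

\begin{proposition}
Two weak solutions of \eqref{spde} with the same initial datum have the same law. Every weak solution is a Markov process.
\end{proposition}

\begin{proof}
Suppose that two solutions give the same law to $(X_{t_0},\dots,X_{t_n})$, where $0=t_0<\dots<t_n$. This is true for $n=0$. Let $F$ be a bounded function of these variables. The functions $\Phi_\delta$ do not depend on the solution. So Proposition \ref{cond-law} shows that $\E[F\int_0^te^{-\la X_{t_n+s},f\ra}ds]$ is the same for both. The paths are continuous, and we may differentiate in $t$. The functions $e^{-\la\cdot,f\ra}$ determine laws on $\cM$, so the law of $(X_{t_0},\dots,X_{t_n},X_{t_n+t})$ is also the same. Uniqueness follows by induction.

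Proposition \ref{cond-law} also shows, after differentiation in $t$, that $\E[e^{-\la X_{s_0+t},f\ra}\mid\mathcal F_{s_0}]$ is almost surely a function of $X_{s_0}$. This is the Markov property.
\end{proof}

Together with Proposition \ref{exist}, this completes the proof of Theorem \ref{main}.

\end{document}
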